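\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}\newtheorem{Exa}[Thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Boundary regularity of infinitesimal automorphisms]
{Boundary regularity of infinitesimal automorphisms of arbitrary smoothly bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the identity component of the automorphism group of any bounded
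domain in $\C^N$ with smooth boundary acts smoothly on the closure of the domain.
No pseudoconvexity, finite type or nondegeneracy condition is assumed, and the
Bergman projection may be irregular. The main step is a maximum principle for the
singularities of solutions of the Chern--Moser equation on an arbitrary smooth
hypersurface. It implies that the Chern--Moser operator of a smoothly bounded domain
is globally hypoelliptic and has closed range. As an application, we obtain smooth
extension theorems for biholomorphisms of domains with symmetries.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the continuous symmetries of a smoothly
bounded domain in $\C^N$ are always symmetries of its boundary, however degenerate
the Levi form may be. Throughout, smooth means $C^\infty$.

Infinitesimal CR automorphisms of Levi degenerate hypersurfaces have been studied in
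much detail. Kol\'a\v r, Meylan and Zaitsev \cite{KMZ} extended the operator of Chern
and Moser \cite{CM} to hypersurfaces of finite Catlin multitype, and Kol\'a\v r and
Meylan \cite{KM} classified the polynomial models in $\C^3$ with nonlinear symmetries.
This theory works with Taylor expansions at a point of the hypersurface. It says
something about the automorphisms of a domain only if they are known to extend smoothly
to the boundary.

Whether they always do is a long-standing problem. Fefferman \cite{F} proved smooth
extension of biholomorphisms between strongly pseudoconvex domains. Bell and Ligocka
\cite{BL} (see also \cite{Be}) reduced the general question to Condition R, the
regularity of the Bergman projection. Condition R holds for pseudoconvex domains of
finite type \cite{Ca}, for domains with a plurisubharmonic defining function \cite{BS},
and for domains with transverse symmetries which are assumed to act smoothly \cite{Ba1}.
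But it fails in general \cite{Ba2}, even for pseudoconvex domains in $\C^2$ \cite{Ch}.
The reflection principle gives extension for real analytic boundaries which are
pseudoconvex or lie in $\C^2$ (\cite{DF}, \cite{DP}). A recent account of the known
extension theorems for automorphisms is given in \cite[Section 4]{TJ}. Without such
hypotheses, to our knowledge, it was not known that a holomorphic circle action on a
smoothly bounded pseudoconvex domain extends even continuously to the boundary.

Our main result solves the problem for the identity component $\Aut^0(\Om)$ of the
automorphism group. Its Lie algebra $\aut(\Om)$ consists of the complete holomorphic
vector fields on $\Om$.

\begin{Thm}\label{main}
Let $\Om\subset\C^N$ be a bounded domain with smooth boundary. Then every
$T\in\aut(\Om)$ extends smoothly to $\ov\Om$. Every element of $\Aut^0(\Om)$ extends to a
diffeomorphism of $\ov\Om$, and the action
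$$\Aut^0(\Om)\times\ov\Om\longrightarrow\ov\Om$$
is smooth.
\end{Thm}

\begin{Cor}\label{cr}
If moreover $N\ge2$ and $\partial\Om$ is connected, then restriction to the boundary is
an isomorphism of $\aut(\Om)$ onto the Lie algebra of smooth infinitesimal CR
automorphisms of $\partial\Om$.
\end{Cor}

The proof rests on a local result. Let $M\subset\C^N$ be a smooth real hypersurface with
defining function $\rho$, and write $\rho_j=\partial\rho/\partial Z_j$. A holomorphic
function $G$ on one side of $M$ is called tempered if it grows at most like a negative
power of the distance to $M$. It then has a distribution boundary value $bG$ on $M$.

\begin{Def}\label{op}
Let $Y=\sum Y^j\partial_{Z_j}$ be a tempered holomorphic vector field on one side of $M$.
The Chern--Moser operator of $M$ assigns to $Y$ the distribution
$$L(Y)=\Re\sum_{j=1}^N\rho_j\,bY^j .$$
The singular set $\Sigma(Y)$ is the closed set of points of $M$ near which $Y$ does not
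extend smoothly to $M$.
\end{Def}

On a polynomial model this is, up to normalization, the operator of \cite{CM} and
\cite{KMZ}. Its kernel consists of the infinitesimal CR automorphisms. Solutions of
$L(Y)=0$ can be singular, but the next theorem shows that their singularities satisfy a
maximum principle.

\begin{Thm}\label{local}
Let $M$ and $Y$ be as in Definition \ref{op}, and assume that $L(Y)$ is smooth. Let
$p\in\Sigma(Y)$, and let $\varphi$ be a smooth real function near $p$ whose restriction to
$\Sigma(Y)$ has a local maximum at $p$. Then the kernel of the Levi form of $M$ at $p$
contains a vector $v\ne0$ such that
$$\sum_{j,l}\varphi_{j\bar l}(p)\,v_j\bar v_l\le0 .$$
\end{Thm}

In particular, $\Sigma(Y)$ consists of Levi degenerate points, and no smooth strictly
plurisubharmonic function has a local maximum on it. Sets with this kind of property
were studied by S\l odkowski \cite{Sl}. A nonempty compact set in $\C^N$ cannot have it,
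which leads to the following global statement. We write $A^\infty(\Om)$ for the space of
holomorphic functions on $\Om$ which are smooth on $\ov\Om$.

\begin{Thm}\label{global}
Let $\Om\subset\C^N$ be a bounded domain with smooth boundary. If $Y$ is a tempered
holomorphic vector field on $\Om$ and $L(Y)$ is smooth, then $Y\in A^\infty(\Om)^N$. The
operator
$$L:A^\infty(\Om)^N\longrightarrow C^\infty(\partial\Om,\R)$$
has finite dimensional kernel and closed range.
\end{Thm}

Theorem \ref{main} also has consequences for maps between different domains. In the first
of them nothing is required of the target beyond smoothness.

\begin{Thm}\label{trans}
Let $F:\Om\to\Om'$ be a biholomorphism of smoothly bounded domains in $\C^N$. Then $F$
extends as a local diffeomorphism at every point $p\in\partial\Om$ such that
$T\rho(p)\neq0$ for some $T\in\aut(\Om)$. If this holds at all boundary points, for
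example if $\Om$ is a Reinhardt domain, then $F$ extends to a diffeomorphism
$\ov\Om\to\ov{\Om'}$.
\end{Thm}

In the second, the target is not even assumed to be smooth. Recall that a domain $D$ is
balanced if $\lambda D\subset D$ whenever $|\lambda|\le1$.

\begin{Thm}\label{bal}
Every biholomorphism from a smoothly bounded domain $\Om\subset\C^N$ onto a bounded balanced
domain $D$ extends to a smooth embedding of $\ov\Om$ into $\C^N$. Hence a bounded balanced
domain with nonsmooth boundary is not biholomorphic to any smoothly bounded domain.
\end{Thm}

We do not settle the extension problem for general biholomorphisms, or for automorphisms
outside the identity component.

Let us indicate which ingredients come from earlier work. The reflection argument in Lemma
\ref{refl}, and the differentiation of the tangency equation along CR vector fields, are
classical. F\"urd\"os and Lamel \cite{FL} used this method to prove smoothness of
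infinitesimal CR automorphisms under a nondegeneracy condition, and theirs is the closest
local result known to us. We replace nondegeneracy by a second derivative test with a weight
of variable order (Lemma \ref{weight}). The use of a large plurisubharmonic weight to absorb
bounded errors goes back to Kohn \cite{Ko}. Lemma \ref{time} is a quantitative form of the
Bernstein--Siciak theorem on separate analyticity \cite{Si}. Lemma \ref{tang} combines it
with a lemma of Bell \cite{Be}, the part of the Bell--Ligocka method which does not need
Condition R.

In Section 2 we fix notation and state the facts which we quote. Section 3 contains the
local estimates, and Section 4 the proofs of Theorems \ref{local} and \ref{global}. Section 5
treats complete vector fields and proves the remaining results.

\section{Preliminaries}

We take for $\rho$ the signed distance to $M$, and denote by $\Om$ the side where $\rho<0$.
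The distance from a point of $\Om$ to $M$ is denoted by $\delta$, so $\delta=-\rho$ near $M$.
For a smooth function $f$ and $v\in\C^N$ we write
$$f_v=\sum_j f_jv_j,\qquad f_{v\bar v}=\sum_{j,l}f_{j\bar l}\,v_j\bar v_l .$$
For a holomorphic vector field $Y$, we let $|\nabla^kY|$ be the Euclidean norm of the vector
$(\partial^\alpha Y^j)_{|\alpha|=k,\,1\le j\le N}$. Its logarithm is plurisubharmonic.

\begin{Def}
A holomorphic function $G$ on $\Om$ is tempered if near each point of $M$ it satisfies
$|G|\le C\delta^{-s}$ for some $C,s>0$.
\end{Def}

By the Cauchy estimates, the derivatives of order $k$ of such a function are
$O(\delta^{-s-k})$. Its restrictions to a smooth family of hypersurfaces in $\Om$, approaching
$M$ with nonzero speed, converge to a CR distribution $bG$ which does not depend on the family
(see \cite{St} and \cite[Chapter VII]{BER}).

The vector fields
$\bar L_{lm}=\rho_{\bar l}\,\partial_{\bar Z_m}-\rho_{\bar m}\,\partial_{\bar Z_l}$ span the CR
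bundle of $M$. We put
\begin{equation}\label{alm}
a^{lm}_j=\bar L_{lm}\rho_j=\rho_{\bar l}\,\rho_{j\bar m}-\rho_{\bar m}\,\rho_{j\bar l}.
\end{equation}
A vector $v$ lies in the kernel of the Levi form if and only if $\rho_v=0$ and
$\sum_ja_j^{lm}v_j=0$ for all $l,m$. At any point near $M$ and for any $v$ we have
\begin{equation}\label{levi}
\Big(\sum_l|\rho_l|^2\Big)\rho_{v\bar v}
=\sum_{l,m}\rho_l\,\bar v_m\sum_ja_j^{lm}v_j+\ov{\rho_v}\sum_{j,l}\rho_{j\bar l}\,v_j\,\rho_l .
\end{equation}

Now let $\Om$ be bounded. By a theorem of H.~Cartan (see \cite{N}), $\Aut(\Om)$ is a real Lie
group acting real analytically on $\Om$. Its one-parameter subgroups $g_t$ are the flows
$\partial_tg_t=T\circ g_t$ of the fields $T\in\aut(\Om)$. Let $A^2(\Om)$ be the space of square
integrable holomorphic functions, with inner product $\langle\cdot,\cdot\rangle$.

\begin{Lem}[Bell \cite{Be}]\label{bell}
Let $\Om$ be smoothly bounded, $\phi\in C^\infty(\ov\Om)$ and $m\in\mathbb N$. There is
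$\phi_m\in C^\infty(\ov\Om)$ such that $\phi_m=O(\delta^m)$ and
$\int_\Om G\phi=\int_\Om G\phi_m$ for all $G\in A^2(\Om)$.
\end{Lem}

\begin{proof}
Extend $\rho$ to a smooth defining function on $\ov\Om$, and choose smooth $\theta_j$ with
$\sum\theta_j\rho_{\bar j}=1$ near $\partial\Om$. If $\phi=\rho^l\psi$ with $\psi$ smooth,
subtract $\frac1{l+1}\sum_j\partial_{\bar Z_j}(\rho^{l+1}\psi\theta_j)$. This raises the order of
vanishing by one. It does not change the integral, since $\rho^{l+1}\psi\theta_j$ belongs to the
Sobolev space $W^1_0(\Om)$ and $G$ is holomorphic.
\end{proof}

\section{Estimating the derivatives of $Y$}

In this section $Y$ is a tempered holomorphic vector field on one side $\Om$ of a smooth
hypersurface $M$. A function is called flat on a set if all its derivatives tend to zero there
faster than any power of the distance.

\begin{Lem}\label{refl}
Let $a_1,\dots,a_N$ be smooth functions on $M$, and assume that $\Re\sum a_j\,bY^j$ is smooth near
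$p\in M$. Then the $a_j$ have smooth extensions $\tilde a_j$ to a neighbourhood of $p$ in $\C^N$
such that $\Phi=\sum\tilde a_jY^j$ is smooth up to $M$ near $p$.
\end{Lem}

\begin{proof}
Choose affine coordinates $(z,w)\in\C^{N-1}\times\C$ centered at $p$ in which $\Om$ is given by
$\Im w>f(z,\Re w)$, where $f(0)=0$ and $df(0)=0$. Write $\zeta=\xi+i\tau$. By Borel's theorem there
is a smooth function $\kappa(z,\zeta)$ such that $\kappa(z,\xi)=\xi+if(z,\xi)$ and
$\partial_{\bar\zeta}\kappa$ is flat on $\{\tau=0\}$. Setting $w=\kappa(z,\zeta)$, we obtain smooth
local coordinates $(z,\zeta)$ in which $\Om=\{\tau>0\}$ and $\tau$ is comparable to $\delta$.
Choose the extensions so that $\partial_{\bar\zeta}\tilde a_j$ is flat on $\{\tau=0\}$. Since
$\partial_{\bar\zeta}Y^j=(\partial_wY^j)\,\partial_{\bar\zeta}\kappa$, the function $\Phi$ has the
following two properties:
\begin{enumerate}
\item each derivative of $\Phi$ is bounded by a negative power of $\tau$;
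\item $\partial_{\bar\zeta}\Phi$ is flat on $\{\tau=0\}$.
\end{enumerate}
The real part of the boundary value of $\Phi$ is smooth. Subtracting from $\Phi$ a smooth extension of
this real part which satisfies (2), we may assume that it is zero.

Suppose that $|\Phi|\le C\tau^{-s}$, and fix an integer $m>s+1$. For a test function $\chi(\xi)$ put
$I(\tau)=\int\Phi(z,\xi+i\tau)\chi(\xi)\,d\xi$. By (2), $\partial_\tau\Phi-i\partial_\xi\Phi$ is
flat, so integration by parts gives $|I^{(l)}(\tau)|\le C\tau^{-s}\|\chi\|_{C^m}$ for $l\le m$. By
Taylor's formula, $I$ and $I'$ are bounded by $C\|\chi\|_{C^m}$, uniformly in $z$. Hence for each $z$
the function $\Phi(z,\cdot)$ has a distribution boundary value $\beta_z$, which depends continuously
on $z$. It follows that $\beta_z+\ov{\beta_z}=0$ for every $z$.

Define $\Psi(z,\zeta)=\Phi(z,\zeta)$ for $\tau>0$ and $\Psi(z,\zeta)=-\ov{\Phi(z,\bar\zeta)}$ for
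$\tau<0$. By the bound on $I$, the formula
$$\Psi_z(\chi)=\lim_{\eps\to0}\int_{|\tau|>\eps}\Psi(z,\zeta)\,\chi(\xi,\tau)\,d\xi\,d\tau$$
defines a family of distributions in $\zeta$, bounded in the dual of $C^m$. The boundary values of
$\Psi(z,\cdot)$ from the two sides are $\beta_z$ and $-\ov{\beta_z}$, so they agree. Therefore
$\partial_{\bar\zeta}\Psi_z$ has no jump term, and by (2) it is a smooth function with bounds uniform
in $z$. The interior estimates for the elliptic operator $\partial_{\bar\zeta}$ now bound all
$\zeta$-derivatives of $\Psi_z$ near $0$, uniformly in $z$.

Every derivative of $\Phi$ with respect to $\Re z$ and $\Im z$ again satisfies (1) and (2) and has
purely imaginary boundary value. The same argument applies to it. Thus all derivatives of $\Phi$ are
bounded near $p$.
\end{proof}

For the rest of this section we assume that $L(Y)$ is smooth. The next lemma shows that, up to lower
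order terms, the derivatives of $Y$ of any fixed order point into the kernel of the Levi form.

\begin{Lem}\label{null}
Let $a=(a_j)$ be either $(\rho_j)$ or one of the vectors $(a_j^{lm})$ in \eqref{alm}. Near each point
of $M$, and for each multiindex $\alpha$ with $|\alpha|=k\ge1$, we have
\begin{equation}\label{est}
\Big|\sum_ja_j\,\partial^\alpha Y^j\Big|\le C\Big(1+\sum_{i<k}|\nabla^iY|+\delta\,|\nabla^kY|\Big)
\quad\text{in }\Om .
\end{equation}
\end{Lem}

\begin{proof}
Lemma \ref{refl}, applied to $a_j=\rho_j$, shows that $h=\sum\rho_j\,bY^j$ is smooth on $M$. Since
the $bY^j$ are CR distributions, $\sum a_j^{lm}\,bY^j=\bar L_{lm}h$ is smooth as well. So Lemma
\ref{refl} applies to each $a$ in the statement. Apply $\partial^\alpha$ to the function
$\sum\tilde a_jY^j$, which is smooth up to $M$. The Leibniz rule gives
$$\Big|\sum_j\tilde a_j\,\partial^\alpha Y^j\Big|\le C\Big(1+\sum_{i<k}|\nabla^iY|\Big).$$
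Finally $\tilde a_j-a_j=O(\delta)$, because these smooth functions agree on $M$.
\end{proof}

We now come to the main estimate. Write $\Sigma=\Sigma(Y)$. Let $B$ be a small open ball centered at a
point of $M$, such that $\delta<1$ and $|\nabla^kY|\le C_k\delta^{-s-k}$ on $\Om\cap\ov B$ for all $k$.

\begin{Lem}\label{weight}
Let $\varphi$ be a smooth real function near $\ov B$, and let $\eta>0$. Assume that
\begin{enumerate}
\item $\varphi\le0$ on $\Sigma\cap\ov B$, and $\varphi\le-\eta$ on $\Sigma\cap\partial B$;
\item $\varphi_{v\bar v}>0$ for each $v\ne0$ in the kernel of the Levi form at a point of $M\cap\ov B$.
\end{enumerate}
For $k\ge1$ put $K=2(s+k)/\eta$ and $\sigma=\max(2,\,3-K\varphi)$. Then the function
$$W(Z)=\delta(Z)^{\sigma(Z)}\,|\nabla^kY(Z)|$$
is bounded on $\Om\cap\ov B$.
\end{Lem}

\begin{proof}
Assume that $W$ is unbounded. For $\eps>0$ let
$$W_\eps=\Big(\frac{\delta}{\delta+\eps}\Big)^{s+k}W .$$
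Since $\sigma\ge2$, we have $W_\eps\le C\eps^{-s-k}\delta^2$. So $W_\eps$ attains its maximum over
$\Om\cap\ov B$ at some point $Z_\eps$. As $\eps\to0$, the functions $W_\eps$ increase to $W$, hence
$W(Z_\eps)\ge W_\eps(Z_\eps)\to\infty$.

We pass to a sequence $\eps\to0$ along which $Z_\eps$ converges to a point $q$. Then $W$ is unbounded
near $q$, so $q\in\Sigma$. Near $\Sigma\cap\partial B$ we have $\varphi<-\eta/2$, hence $\sigma\ge s+k$
and $W$ is bounded. Therefore $q\in B$. Since $\varphi(q)\le0$, we have $\sigma=3-K\varphi$ near $q$. Put
$$\delta_\eps=\delta(Z_\eps),\qquad A_\eps=|\nabla^kY(Z_\eps)| .$$
Then $\delta_\eps\to0$, and $\delta_\eps A_\eps\ge W(Z_\eps)\to\infty$. All constants below are
independent of $\eps$.

\smallskip
\emph{Step 1. The lower derivatives at $Z_\eps$.} Let $n_\eps$ be the inner unit normal through
$Z_\eps$. There is $t_0>0$ such that for small $\eps$ the points $Z_\eps+tn_\eps$, $0\le t\le t_0$, lie in
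$\Om\cap B$, at distance $\delta_\eps+t$ from $M$. The factor $\delta/(\delta+\eps)$ increases with
$\delta$. So the maximality of $W_\eps(Z_\eps)$ implies $W(Z_\eps+tn_\eps)\le W(Z_\eps)$. Since $\sigma$ is
Lipschitz and $t\,|\log(\delta_\eps+t)|$ is bounded, we obtain
$$|\nabla^kY(Z_\eps+tn_\eps)|\le CA_\eps\Big(\frac{\delta_\eps}{\delta_\eps+t}\Big)^{\sigma(Z_\eps)}
\le CA_\eps\Big(\frac{\delta_\eps}{\delta_\eps+t}\Big)^{2}.$$
The endpoints $Z_\eps+t_0n_\eps$ stay in a compact subset of $\Om$. Taylor's formula along the segment
thus gives, for $i<k$,
$$|\nabla^iY(Z_\eps)|\le C+C\int_0^{t_0}|\nabla^kY(Z_\eps+tn_\eps)|\,dt\le C+C\delta_\eps A_\eps .$$
Hence the right hand side of \eqref{est} at $Z_\eps$ is at most $C\delta_\eps A_\eps$.

\smallskip
\emph{Step 2. An almost null direction.} Choose $\alpha$ with $|\alpha|=k$ and
$|\partial^\alpha Y(Z_\eps)|\ge cA_\eps$, and let
$$v=v_\eps=\partial^\alpha Y(Z_\eps)/|\partial^\alpha Y(Z_\eps)| .$$
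By Lemma \ref{null} and Step 1, at the point $Z_\eps$ we have
\begin{equation}\label{almost}
\rho_v=O(\delta_\eps),\qquad\sum_ja_j^{lm}v_j=O(\delta_\eps).
\end{equation}
By \eqref{levi}, also $\rho_{v\bar v}=O(\delta_\eps)$. Consequently, at $Z_\eps$,
\begin{equation}\label{logd}
(\log\delta)_v=\frac{\rho_v}{\rho}=O(1),\qquad
(\log\delta)_{v\bar v}=\frac{\rho_{v\bar v}}{\rho}-\frac{|\rho_v|^2}{\rho^2}=O(1).
\end{equation}
By \eqref{almost}, every limit of the unit vectors $v_\eps$ lies in the kernel of the Levi form at $q$.
Assumption (2) therefore gives $\varphi_{v\bar v}(Z_\eps)\ge c>0$ for small $\eps$.

\smallskip
\emph{Step 3. The second derivative test.} Near $Z_\eps$ we have
$$\log W_\eps=\log|\nabla^kY|+(3-K\varphi)\log\delta+\theta_\eps(\log\delta),$$
where $\theta_\eps(x)=(s+k)\big(x-\log(e^x+\eps)\big)$. The first two derivatives of $\theta_\eps$ are
bounded by $s+k$, and the first summand is plurisubharmonic. We evaluate the complex Hessian at $Z_\eps$
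in the direction $v$. By \eqref{logd}, every term in which $\log\delta$ is differentiated is bounded.
Since $Z_\eps$ is an interior maximum point,
$$0\ge(\log W_\eps)_{v\bar v}\ge K\varphi_{v\bar v}\log\frac1{\delta_\eps}-C
\ge cK\log\frac1{\delta_\eps}-C .$$
This is impossible for small $\eps$.
\end{proof}

\section{Proofs of Theorems \ref{local} and \ref{global}}

\begin{proof}[Proof of Theorem \ref{local}]
Suppose that $\varphi_{v\bar v}(p)>0$ for all $v\neq0$ in the kernel of the Levi form at $p$. (This is
vacuously true if the kernel is trivial.) Replace $\varphi$ by $\varphi-\varphi(p)-|Z-p|^4$, which has the
same Hessian at $p$. Let $B$ be the ball of radius $r$ centered at $p$. For small $r$, condition (1) of Lemma
\ref{weight} holds with $\eta=r^4$. So does condition (2), because a limit of unit null vectors of the Levi
form is again a null vector.

The set $U=B\cap\{\varphi>-\eta/4\}$ is a neighbourhood of $p$ which does not depend on $k$. On $U$ we have
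$\sigma\le3+(s+k)/2$, so Lemma \ref{weight} yields
$$|\nabla^kY|\le C_k\,\delta^{-3-(s+k)/2}\quad\text{on }\Om\cap U,\qquad k\ge1 .$$
Given $l$, choose $k$ so large that $k-l>3+(s+k)/2$. Taylor's formula along the inner normals gives
$$|\nabla^lY|\le C+C\int_0^{t_0}t^{k-l-1}\,t^{-3-(s+k)/2}\,dt<\infty$$
on a smaller one-sided neighbourhood of $p$, which is independent of $l$. Thus $Y$ is smooth up to $M$ near
$p$, contrary to $p\in\Sigma(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
The set $\Sigma(Y)\subset\partial\Om$ is compact. If it were nonempty, the function $\varphi=|Z|^2$ would
attain a maximum on it, contradicting Theorem \ref{local}. This proves the first assertion.

Consider the real vector space of holomorphic vector fields $Y$ which are continuous on $\ov\Om$ and for which
$L(Y)$ is smooth. With the seminorms $\|Y\|_{C^0}$ and $\|L(Y)\|_{C^m}$ it is a Fr\'echet space, and we have just
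seen that it equals $A^\infty(\Om)^N$. By the open mapping theorem, for each $k$ there are $m$ and $C$ such that
\begin{equation}\label{apriori}
\|Y\|_{C^k(\ov\Om)}\le C\big(\|L(Y)\|_{C^m(\partial\Om)}+\|Y\|_{C^0(\ov\Om)}\big).
\end{equation}
Take $k=1$. By the Arzel\`a--Ascoli theorem, the $C^0$ unit ball of $\ker L$ is compact, so $\ker L$ has finite
dimension. Choose a complement of $\ker L$ which is closed in the $C^0$ norm. On it we have
$\|Y\|_{C^0}\le C\|L(Y)\|_{C^m}$, since otherwise \eqref{apriori} and compactness would produce a nonzero element of
$\ker L$ in the complement. Together with \eqref{apriori} for all $k$, this shows that the range is closed.
\end{proof}

\section{Complete vector fields}

In this section $\Om$ is a bounded domain with smooth boundary, $T\in\aut(\Om)$, and $g_t$ is the flow of $T$. Nothing
is known at the outset about the boundary behaviour of $T$. The two lemmas below show that $T$ satisfies the
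hypotheses of Theorem \ref{global}.

\begin{Lem}\label{time}
For each $m\ge1$ there is $C_m$ such that
$$|\partial_t^mg_t(Z)|\le C_m\,\delta(Z)^{-m},\qquad t\in\R,\ Z\in\Om .$$
In particular $|T|\le C/\delta$, so $T$ is tempered.
\end{Lem}

\begin{proof}
Fix a closed ball $B_0\subset\Om$. There is $r>0$ such that the complex flow $\exp(\zeta T)$ maps $B_0$ into $\Om$ for
$|\zeta|<2r$. For $Z\in B_0$, the formula $g_{t+\zeta}(Z)=g_t(\exp(\zeta T)Z)$ extends $t\mapsto g_t(Z)$ holomorphically
to the strip $|\Im t|<2r$. The extension takes values in the bounded set $\Om$.

We decompose $g_t$ according to the frequency in $t$. Let $\chi\in C_0^\infty(-2,2)$ be equal to one on $[-1,1]$, and let
$k_0$ be its inverse Fourier transform. For $j\ge1$, let $k_j^\pm$ be the inverse Fourier transform of the part of
$\chi(2^{-j}\xi)-\chi(2^{1-j}\xi)$ supported in $\{\pm\xi>0\}$. This part is supported in
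$2^{j-1}\le\pm\xi\le2^{j+1}$. So the $k_j^\pm$ are entire, rapidly decreasing on horizontal strips, and by scaling
\begin{equation}\label{ker}
\int_\R|\partial_t^mk_j^\pm(t\pm iy)|\,dt\le C_m2^{jm}\exp(-2^{j-2}y),\qquad y\ge0 .
\end{equation}
Put
$$g_j^\pm(t,Z)=\int_\R k_j^\pm(t-\tau)\,g_\tau(Z)\,d\tau ,$$
and define $g^0$ in the same way from $k_0$. These maps are holomorphic in $Z$. Since $g_t(Z)$ is bounded and continuous
in $t$, we have $g_t=g^0+\sum_{j\ge1}(g_j^++g_j^-)$ pointwise. All $t$-derivatives of $g^0$ are bounded.

By \eqref{ker} with $y=0$, we have $|\partial_t^mg_j^\pm|\le C_m2^{jm}$ on $\Om$. For $Z\in B_0$ we may move the contour
to $\Im\tau=\mp r$, which gives
$$|\partial_t^mg_j^\pm|\le C_m2^{jm}\exp(-2^{j-2}r)\quad\text{on }B_0 .$$
Let $\omega$ be the continuous function on $\ov\Om$ which equals one on $B_0$, vanishes on $\partial\Om$ and is harmonic in
$\Om\setminus B_0$. By the Hopf lemma, $\omega\ge c\delta$. The function $\log|\partial_t^mg_j^\pm(t,\cdot)|$ is subharmonic,
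so the maximum principle yields
$$|\partial_t^mg_j^\pm(t,Z)|\le C_m2^{jm}\exp\big(-2^{j-2}r\,\omega(Z)\big)
\le C_m2^{jm}\exp\big(-c'2^j\delta(Z)\big).$$
Summing over $j$ proves the lemma.
\end{proof}

\begin{Lem}\label{tang}
We have $L(T)=0$ in the sense of distributions on $\partial\Om$.
\end{Lem}

\begin{proof}
The operators
$$U_ta=(\det Dg_t)\cdot(a\circ g_t)$$
form a unitary group on $A^2(\Om)$. Let $a$ be a holomorphic polynomial. By Lemma \ref{time} and the Cauchy estimates,
$$|\partial_t^mU_ta|\le C\delta^{-N-2},\qquad m=0,1,2,$$
uniformly in $t$. Apply Lemma \ref{bell} to $\phi=\bar a$. We obtain
$$\mu(t):=\langle U_ta,a\rangle=\int_\Om(U_ta)\,\phi_{N+2},\qquad\phi_{N+2}=O(\delta^{N+2}).$$
Hence $\mu$ is of class $C^2$, by dominated convergence. By unitarity,
$$\|U_ta-a\|^2=2\mu(0)-\mu(t)-\mu(-t)=O(t^2).$$
So the quotients $(U_ta-a)/t$ are bounded in $A^2(\Om)$. As $t\to0$ they converge locally uniformly to
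$$\mathcal Ta:=Ta+a\dv T,\qquad\text{where }\dv T=\sum_j\partial T^j/\partial Z_j .$$
Therefore $\mathcal Ta\in A^2(\Om)$, and the convergence also holds weakly in $A^2(\Om)$. Taking $a=1$ and $a=Z_j$, we see
that $\dv T$ and the $T^j$ are square integrable.

Let $a$ and $e$ be holomorphic polynomials. Differentiating $\langle U_ta,e\rangle=\langle a,U_{-t}e\rangle$ at $t=0$ gives
$$\langle\mathcal Ta,e\rangle+\langle a,\mathcal Te\rangle=0 .$$
The real vector field $X=T+\ov T$ has Euclidean divergence $2\Re\dv T$, so this identity reads
\begin{equation}\label{div}
\int_\Om\dv(\phi X)=0
\end{equation}
for $\phi=a\bar e$. Polynomials in $Z$ and $\bar Z$ are dense in $C^1(\ov\Om)$, and $X$ and its divergence are integrable.
Hence \eqref{div} holds for all $\phi\in C^\infty(\ov\Om)$. On the other hand, the divergence theorem gives
$$\int_{\{\delta>\eps\}}\dv(\phi X)=2\int_{\{\delta=\eps\}}\phi\,\Re\sum_j\rho_jT^j\,dS .$$
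As $\eps\to0$, the left hand side tends to zero, and the right hand side tends to twice the value of $L(T)$ on $\phi\,dS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{time} and \ref{tang} and Theorem \ref{global}, every $T\in\aut(\Om)$ is smooth on $\ov\Om$.

Extend the elements of a basis $T_1,\dots,T_d$ of $\aut(\Om)$ to smooth compactly supported vector fields on $\C^N$. For
$c\in\R^d$, the time one flow of $\sum c_iT_i$ is a diffeomorphism of $\C^N$ depending smoothly on $c$. On $\Om$ it agrees with
the automorphism $\exp(\sum c_iT_i)$, so it preserves $\ov\Om$. For small $c$ these automorphisms form a coordinate
neighbourhood of the identity in $\Aut^0(\Om)$. This neighbourhood generates the group, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr}]
By Theorem \ref{main}, the flow of each $T\in\aut(\Om)$ restricts to a smooth flow of CR diffeomorphisms of $\partial\Om$. The
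restriction is injective by the maximum principle. Conversely, let $X$ be a smooth infinitesimal CR automorphism of
$\partial\Om$. The functions $XZ_j$ are CR, so by the Hartogs--Bochner theorem they extend to functions $T^j\in A^\infty(\Om)$.
For $T=\sum T^j\partial_{Z_j}$, the real field $T+\ov T$ equals $X$ on $\partial\Om$. It is thus tangent to the boundary, and hence
complete in $\Om$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trans}]
The field $T'=F_*T$ is complete on $\Om'$, so both $T$ and $T'$ are smooth up to the boundary. We have $\Re T\rho(p)=0$ and
$T\rho(p)\neq0$. Changing the sign of $T$ if necessary, we may assume that $iT$ points strictly into $\Om$ at $p$. Let $\phi_t$ and
$\phi'_t$ be the flows of smooth compactly supported extensions of $iT$ and $iT'$. There are $t_0>0$ and a neighbourhood $U$ of $p$
such that $\phi_t(U\cap\ov\Om)\subset\Om$ for $0<t\le t_0$. For $Z\in U\cap\Om$, the curve $t\mapsto F(\phi_t(Z))$ is an integral
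curve of $iT'$. Hence
$$F=\phi'_{-t_0}\circ F\circ\phi_{t_0}\quad\text{on }U\cap\Om .$$
The right hand side is a diffeomorphism on a full neighbourhood of $p$.

If this applies at all boundary points, $F$ extends to a local diffeomorphism of $\ov\Om$ onto $\ov{\Om'}$, taking boundary to
boundary. It is injective because it is injective on $\Om$.

Finally, on a Reinhardt domain the fields $iZ_j\partial_{Z_j}$ are complete, and $\rho_j=0$ wherever $Z_j=0$, by symmetry. As
$d\rho\ne0$, at each boundary point some $Z_j\rho_j$ is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bal}]
Let $F:\Om\to D$ be the biholomorphism, and let $V$ be the pull-back of $-\sum Z_j\partial_{Z_j}$. Since $D$ is invariant under
rotations, $iV\in\aut(\Om)$. So $V$ is smooth on $\ov\Om$. Let $\phi_t$ be the flow of a smooth compactly supported extension of $V$.
For $t\ge0$ we have $\phi_t=F^{-1}\circ(e^{-t}F)$ on $\Om$. For large $t$ the set $e^{-t}D$ is relatively compact in $D$, and hence
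$\phi_t(\ov\Om)\subset\Om$. For such $t$, the map $e^tF\circ\phi_t$ is a smooth embedding of a neighbourhood of $\ov\Om$ into $\C^N$,
and it coincides with $F$ on $\Om$.
\end{proof}

We close with two examples which show the role of the hypotheses.

\begin{Exa}
Let $M=\{\Im w=0\}\subset\C^2$ and $Y=\sqrt w\,\partial_z$ on $\{\Im w>0\}$. Then $L(Y)=0$, and $\Sigma(Y)$ is the complex line
$\{w=0\}$. So the singular set in Theorem \ref{local} need not be empty.
\end{Exa}

\begin{Exa}
Let $E$ be an elliptic curve with invariant vector field $\partial_z$, and let $\Om=E\times\{|w|<1\}\subset E\times\C$. This is a
relatively compact domain with smooth boundary. The field $f(w)\partial_z$ is complete for every holomorphic function $f$ on the disc.
Thus the regularity of complete vector fields fails in manifolds which carry no strictly plurisubharmonic function. Barrett \cite{Ba3}
found biholomorphic domains in complex manifolds whose boundaries are not CR equivalent.
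\end{Exa}

\end{document}
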